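# KP-I is globally well-posed in $L^2$ and scatters for small data in the critical space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the KP-I equation on $\mathbb R^2$ is globally well-posed, and scatters, for small data in the scaling-critical space $\dot H^{-1/2,0}$. We also prove that it is globally well-posed for arbitrary data in $L^2$. Both proofs treat the Lax operator as a Schrödinger operator with a rough time-dependent potential. The first uses a Christ–Kiselev lemma in the Hilbert–Schmidt class. The second approximates the flow by commuting Bäcklund maps.

## 1. Introduction

We study real solutions of the KP-I equation
$$u_t=\Lambda u-3\partial_x(u^2),\qquad \Lambda=-\partial_x^3+3\partial_x^{-1}\partial_y^2,\qquad (x,y)\in\mathbb R^2. \tag{1}$$
It conserves the $L^2$ norm. The scaling $u\mapsto\lambda^2u(\lambda^3t,\lambda x,\lambda^2y)$ preserves the norm of
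$$\mathcal H=\dot H^{-1/2,0}=L^2_y\dot H^{-1/2}_x,\qquad \|u\|_{\mathcal H}^2=\tfrac12\big\||\partial_x|^{-1/2}u\big\|_2^2 .$$

### Previous results

For KP-II, which has the opposite sign of $\partial_x^{-1}\partial_y^2$, Bourgain [Bo] proved global well-posedness in $L^2$. Hadac, Herr and Koch [HHK] proved global well-posedness and scattering for small data in $\mathcal H$.

For KP-I, the flow map is not $C^2$ on any space $H^{s_1,s_2}$ [MST], so Picard iteration fails there. To our knowledge, the best results are the following.

* Global well-posedness holds in the energy space $\{u,\ u_x,\ \partial_x^{-1}u_y\in L^2\}$. This is due to Ionescu, Kenig and Tataru [IKT]; Guo and Molinet [GM] added unconditional uniqueness.
* Local well-posedness holds in $H^{s,0}=L^2_yH^s_x$ for $s>1/2$. This is due to Guo [G] and to Kinoshita, Sanwal and Schippa [KSS].
* Scattering and long-time asymptotics are known for small, regular data in weighted spaces [HN, HIT, DLP].

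Well-posedness in $L^2$ is stated as an open problem in [GPW] and [G].

### New results

Let $\mathcal D=\partial_xH^\infty(\mathbb R^2;\mathbb R)$. This space is dense in the real spaces $L^2$, $\mathcal H$ and $L^2\cap\mathcal H$. Equation (1) defines a global flow $\Phi_t$ on $\mathcal D$ (Lemma 2.1).

**Theorem A.** There is $\varepsilon>0$ such that the solution map on $\mathcal D\cap\{\|u_0\|_{\mathcal H}<\varepsilon\}$ has a unique continuous extension
$$\{u_0\in\mathcal H:\|u_0\|_{\mathcal H}<\varepsilon\}\to C_b(\mathbb R;\mathcal H).$$
The extension is Lipschitz and real analytic. For each $u_0$ in this ball there are $u_\pm\in\mathcal H$ with
$$\|\Phi_tu_0-e^{t\Lambda}u_\pm\|_{\mathcal H}\to0\qquad(t\to\pm\infty).$$
If also $u_0\in L^2$, then this convergence holds in $L^2$ as well.

**Theorem B.** For every $T>0$, the solution map on $\mathcal D$ has a unique continuous extension
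$$L^2(\mathbb R^2)\to C([-T,T];L^2(\mathbb R^2)).$$
The extended maps $\Phi_t$ form a group and conserve the $L^2$ norm. The function $u(t)=\Phi_tu_0$ solves $(u_t+u_{xxx}+3(u^2)_x)_x=3u_{yy}$ in distributions.

These are the KP-I analogues of the two KP-II theorems above. As in [KV], uniqueness means uniqueness as a limit of smooth solutions. We do not claim unconditional uniqueness.

### Method and credit

The Lax operator $i\partial_y+\partial_x^2+u$ is a Schrödinger operator in which $y$ is time. Our starting point is an idea of Hadama [H1], developed for the Hartree equation with infinitely many particles. There, a Strichartz estimate for densities is converted by duality [FS] into a Schatten bound. Time ordering is then restored by a Christ–Kiselev type lemma *inside the Schatten class*, and the Dyson series is summed by multilinear estimates.

Section 3 carries out this scheme at the exponent $L^2_y$, where the argument of [CK] just fails. In place of the Gohberg–Kreĭn theorem used in [H1], we use a support property of triple traces. The scattering transform of KP-I [Ma, Z] then becomes an analytic change of coordinates near $0\in\mathcal H$, which gives Theorem A. Propagators for potentials in $L^2_t\dot H^{-1/2}_x$ were recently constructed in [H2] to study nonlocal NLS equations. Section 3 is self-contained, but we claim no priority for that linear theory.

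For Theorem B we solve the same Schrödinger equation, with a potential in $L^2_{x,y}$, around a non-decaying state. Operator-norm bounds suffice there. The argument is a discrete version of the commuting-flows method of Killip and Vişan [KV]. It uses the classical binary Darboux transformation [MS], viewed as a discrete time step as in [Mi], and function spaces modelled on [HT].

## 2. Preliminaries

We write $\hat u(\xi,\eta)=\int e^{-i(x\xi+y\eta)}u\,dx\,dy$. On $\{\xi\neq0\}$ we use the coordinates
$$\xi=p-q,\qquad \eta=q^2-p^2,\qquad d\xi\,d\eta=2|\xi|\,dp\,dq .$$
The reflection $(\xi,\eta)\mapsto(-\xi,-\eta)$ exchanges $p$ and $q$. The symbol of $\Lambda$ is $4i(p^3-q^3)$. By the symmetry $(t,x)\mapsto(-t,-x)$, it suffices to treat positive times.

**Lemma 2.1.** For $u_0\in\mathcal D$, equation (1) has a unique global solution with $u,\ \partial_x^{-1}u,\ u_t\in C(\mathbb R;H^\infty)$.

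*Proof.* We use two published results.

* For $s>2$, (1) is locally well-posed in $\{u,\ \partial_x^{-1}u\in H^s\}$ [IN].
* For $s\ge1$, it is globally well-posed, with unconditional uniqueness, in $\{u\in H^{s,0},\ \partial_x^{-1}u_y\in H^{s-1,0}\}$ [GM, Theorem 1.1].

By the usual $H^s$ energy estimate and Duhamel's formula for $\partial_x^{-1}u$, it suffices to bound $u$ and $\nabla u$ in $L^\infty$ on bounded time intervals. The second result bounds all $\partial_x^ku$ and $\partial_x^ku_y$ in $L^2$, and hence all $\partial_x^ku$ in $L^\infty$.

The function $z=u_{yy}$ solves $z_t=\Lambda z-6(uz)_x-6(u_y^2)_x$. Put $e=\|z\|_{H^{1,0}}^2$. Then
$$\|u_y\|_{L^\infty_yH^2_x}^2\lesssim\|u_y\|_{H^{3,0}}\|z\|_{H^{1,0}}\lesssim e^{1/2}.$$
The energy estimate for $z$ therefore gives $e'\lesssim e+e^{1/2}\|u_y^2\|_{H^{2,0}}\lesssim1+e$. So $u_y$ stays bounded. ∎

## 3. Time ordering in the Hilbert–Schmidt class

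In Sections 3 and 4, $\|\cdot\|$ is the norm of $\mathcal H$, and functions may be complex unless stated otherwise. We write $\mathfrak S^2$ for the Hilbert–Schmidt class on $L^2(\mathbb R_x)$. Multiplication by $1_I=1_I(y)$ is an orthogonal projection on $\mathcal H$. So is the restriction $u\mapsto u^\pm$ to frequencies $\pm\xi>0$.

Let $\mathcal C$ be the dense subspace of those $u\in\mathcal H$ whose Fourier transform in $x$, denoted $\tilde u(\xi,y)$, has compact support in $\{\xi\ne0\}$. Then $\mathcal C\subset L^1_yL^\infty_x$. On $\mathcal C$ define
$$\mathcal U_u(y)=e^{-iy\partial_x^2}u(\cdot,y)e^{iy\partial_x^2},\qquad W_n(u_1,\dots,u_n)=\int_{y_1>\dots>y_n}\mathcal U_{u_1}(y_1)\cdots\mathcal U_{u_n}(y_n)\,dy .$$
Write $W_n(u)=W_n(u,\dots,u)$ and $X=W_1$.

In Fourier variables, $X(u)$ has kernel $(2\pi)^{-1}\hat u(p-q,q^2-p^2)$. Hence $X$ extends to a **unitary map** $\mathcal H\to\mathfrak S^2$. This is the dual form of the Ozawa–Tsutsumi identity [OT]. Real functions correspond to self-adjoint operators, and
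$$X(e^{t\Lambda}u)=e^{-4t\partial_x^3}X(u)e^{4t\partial_x^3}. \tag{2}$$
Set
$$[u]=\max_\pm\ \sup_{I\text{ interval}}\|X(1_Iu^\pm)\|_{\rm op}\le\|u\| .$$

We use the bisection of [CK]. Given a finite absolutely continuous measure $\nu$, split $\mathbb R$ repeatedly into intervals of equal measure. Let $\mathcal I_k$ be the $2^k$ intervals of generation $k$, and let $I^-,I^+$ be the left and right halves of $I$. For $n\ge2$ we have $\sum_{I\in\mathcal I_k}\nu(I)^n\to0$. So $\nu^{\otimes n}$-almost every $n$-tuple lies in a smallest interval of the family.

**Lemma 3.1.** For $u_1,u_2\in\mathcal C$,
$$\|W_2(u_1,u_2)\|_{\mathfrak S^2}\lesssim[u_1]^{1/2}\|u_1\|^{1/2}\|u_2\| .$$

*Proof.* For $z=(\xi,\lambda)$ let $\mathsf W(z)=e^{i(\xi x+\lambda D)}$, where $D=-i\partial_x$. These Weyl operators satisfy $\mathsf W(z)\mathsf W(z')=e^{i\varphi(z,z')}\mathsf W(z+z')$ with $\varphi$ real. For $f,g\in L^1\cap L^2$, the operators $\int f\mathsf W$ and $\int g\mathsf W$ are Hilbert–Schmidt, and their product has trace $2\pi\int f(z)g(-z)\,dz$.

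Since $e^{-iy\partial_x^2}e^{i\xi x}e^{iy\partial_x^2}=\mathsf W(\xi,2\xi y)$, we have
$$X(u_j)=\int f_j\mathsf W,\qquad f_j(\xi,2\xi y)=\frac{\tilde u_j(\xi,y)}{4\pi|\xi|},\qquad f_j\in L^1\cap L^2 .$$
Thus $W_2(u_1,u_2)=\int g\mathsf W$ with $|g|\le|f_1|*|f_2|$, and this operator is Hilbert–Schmidt. For $u_3\in\mathcal C$, writing $z_j=(\xi_j,2\xi_jy_j)$, we get the absolutely convergent integral
$$\operatorname{tr}\big(W_2(u_1,u_2)X(u_3)\big)=2\pi\int_{z_1+z_2+z_3=0}1_{y_1>y_2}\,e^{i\varphi(z_1,z_2)}\prod_{j=1}^3f_j(z_j). \tag{3}$$
Without the indicator, the integral equals $\operatorname{tr}(X(u_1)X(u_2)X(u_3))$.

Normalize $\|u_j\|=1$. By duality, it suffices to bound (3) by $C[u_1]^{1/2}$. Bisect with respect to $\nu(I)=\sum_j\|1_Iu_j\|^2$. Splitting $u_j=u_j^++u_j^-$, we may assume that each $\xi_j$ has a fixed sign.

On the domain of integration,
$$\xi_1+\xi_2+\xi_3=0,\qquad \xi_1y_1+\xi_2y_2+\xi_3y_3=0 .$$
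So one index $c$ has the sign opposite to the other two, and **$y_c$ is a strict convex combination of the other two times**. Put $(a,b)=(3,2),(1,3),(1,2)$ for $c=1,2,3$, respectively. Then $y_1>y_2$ if and only if $y_a>y_b$. Almost everywhere on the set where the product of the $f_j$ is nonzero,
$$1_{y_1>y_2}=\sum_k\sum_{I\in\mathcal I_k}1_{I^+}(y_a)1_{I^-}(y_b)1_I(y_c).$$
Hence (3) equals
$$\sum_k\sum_{I\in\mathcal I_k}\operatorname{tr}\big(X(1_{I_1}u_1)X(1_{I_2}u_2)X(1_{I_3}u_3)\big),\qquad (I_a,I_b,I_c)=(I^+,I^-,I).$$
Estimate the first factor in operator norm and the other two in $\mathfrak S^2$. Since $\sum_{I\in\mathcal I_k}\|1_Iu_2\|\|1_Iu_3\|\le1$, the total is at most
$$\sum_{k\ge0}\min\big([u_1],(3\cdot2^{-k})^{1/2}\big)\lesssim[u_1]^{1/2}.\qquad∎$$

The higher terms now follow as in Lyons' extension theorem [Ly].

**Proposition 3.2.** For $u\in\mathcal C$ and $n\ge1$, $\ \|W_n(u)\|_{\mathfrak S^2}\le C^n\|u\|^n$.

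*Proof.* Bisect with respect to $\nu(I)=\|1_Iu\|^2$. Sorting tuples by the smallest interval that contains them gives
$$W_n(u)=\sum_k\sum_{I\in\mathcal I_k}\sum_{j=1}^{n-1}W_j(1_{I^+}u)W_{n-j}(1_{I^-}u).$$
The series converges in operator norm because $u\in L^1_yL^\infty_x$.

Let $c_n$ be the best constant in $\|W_n(u)\|_{\mathfrak S^2}\le c_n\|u\|^n$. Then $c_1=1$, and $c_2<\infty$ by Lemma 3.1. For $n\ge3$,
$$c_n\le\sum_{k\ge0}2^k2^{-(k+1)n/2}\sum_{j=1}^{n-1}c_jc_{n-j}\le2\sum_{j=1}^{n-1}c_jc_{n-j}.$$
Comparison with the Catalan numbers gives $c_n\le C^n$. ∎

By polarization and density, $S(u)=1+\sum_{n\ge1}i^nW_n(u)$ extends to a holomorphic map from a ball about $0$ in $\mathcal H$ to $1+\mathfrak S^2$. On $\mathcal C$ it is the scattering operator of $i\psi_y+\psi_{xx}+u\psi=0$. The following properties extend from $\mathcal C$ by continuity.

* **(S1)** $S(u)$ is unitary if $u$ is real.
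* **(S2)** $S(u)=S(1_{J_n}u)\cdots S(1_{J_1}u)$ for every partition of $\mathbb R$ into intervals $J_1<\dots<J_n$.
* **(S3)** $\|S(u)-1-iX(u)\|_{\mathfrak S^2}\lesssim[u]^{1/2}\|u\|^{3/2}+\|u\|^3$.

## 4. Proof of Theorem A

Define
$$\mathcal J(u)=X^{-1}\big(-i\log S(u)\big)=u+O(\|u\|^2).$$
Fix $r>0$ so small that, on $\{\|u\|<2r\}$, we have $\|S-1\|_{\mathfrak S^2}\le\frac12$ and the map $\mathcal J-\mathrm{Id}$ is $\frac12$-Lipschitz. By the contraction principle, $\mathcal J$ has a holomorphic, $2$-Lipschitz inverse from $\{\|u\|<r/2\}$ into $\{\|u\|<r\}$. By (S1), both maps preserve real functions. Put $\varepsilon=r/4$.

### Linearization of the flow

Let $u(t)=\Phi_tu_0$ with $u_0\in\mathcal D$ and $\|u_0\|<\varepsilon$. Suppose that $\|u(t)\|\le r$ on $[0,T]$. Put $v=\partial_x^{-1}u_y$ and $G=6u\partial_x+3u_x-3iv$, a skew-symmetric operator. Expanding the commutator gives the Lax identity
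$$[\partial_t+4\partial_x^3+G,\ i\partial_y+\partial_x^2+u]=u_t+u_{xxx}+6uu_x-3v_y=0 .$$

Let $U=U(t;y,y')$ be the unitary propagator of $i\psi_y+\psi_{xx}+u(t)\psi=0$. It preserves $H^\infty(\mathbb R)$ and is $C^1$ in $t$ on that space. The Lax identity and uniqueness for this linear equation give
$$\partial_tU=-(4\partial_x^3+G(y))U+U(4\partial_x^3+G(y')).$$
Moreover $S(1_{[y',y]}u)=e^{-iy\partial_x^2}Ue^{iy'\partial_x^2}$, because frequency truncations of $1_{[y',y]}u$ converge in both $\mathcal H$ and $L^1_yL^\infty_x$. For $f,g\in H^\infty(\mathbb R)$ it follows that
$$\Big|\frac d{dt}\big\langle g,\ e^{4t\partial_x^3}S(1_{[y',y]}u(t))e^{-4t\partial_x^3}f\big\rangle\Big|\lesssim\|f\|_{H^1}\|g\|_{H^1}\sum_{s\in\{y,y'\}}\|(u,u_x,v)(t,\cdot,s)\|_{L^\infty_x}.$$
The right side tends to $0$ as $y\to\infty$ and $y'\to-\infty$, uniformly on $[0,T]$. Therefore $S(u(t))=e^{-4t\partial_x^3}S(u_0)e^{4t\partial_x^3}$. By (2), this says $\mathcal J(u(t))=e^{t\Lambda}\mathcal J(u_0)$.

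In particular $\|u(t)\|\le3\|u_0\|<3r/4$. By continuity of $u$ in $\mathcal H$, the identity holds for all times:
$$\Phi_t=\mathcal J^{-1}\circ e^{t\Lambda}\circ\mathcal J . \tag{4}$$
The right side defines the required Lipschitz, analytic extension.

### Scattering

Set $S_t(u)=e^{4t\partial_x^3}S(e^{t\Lambda}u)e^{-4t\partial_x^3}$.

**Claim.** If $u$ is real and $\|u\|<2r$, then $S_t(u)-1$ converges in $\mathfrak S^2$ as $t\to\infty$.

The maps $S_t$ are uniformly Lipschitz, so we may assume $\hat u\in C_c^\infty(\{\xi\ne0\})$. Constants may now depend on $u$. For an interval $J$, let $E_t(J)=e^{-t\Lambda}1_{tJ}e^{t\Lambda}$, and let $E_\infty(J)$ be the Fourier multiplier $1_J(6(p+q))$.

For fixed $\xi\ne0$, $e^{t\Lambda}$ is, up to a phase, a free Schrödinger group in $y$ with group velocity $-6\eta/\xi=6(p+q)$. Its standard large-time asymptotics, with dominated convergence in $\xi$, give
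$$E_t(J)u^\pm\to E_\infty(J)u^\pm\quad\text{in }\mathcal H .$$
This convergence is uniform in $J$. Indeed, split $\mathbb R$ into finitely many intervals on which $\|E_\infty(\cdot)u\|$ is small. Every $J$ is a union of some of them and of subsets of at most two others.

The kernel of $X(u)$ is bounded and compactly supported. Hence $\|E_\infty(J)u\|\lesssim|J|^{1/2}$, and Schur's test gives $\|X(E_\infty(J)u^\pm)\|_{\rm op}\lesssim|J|$.

Partition $\mathbb R$ into two half-lines with $E_\infty(J)u=0$ and $O(1/\ell)$ intervals of length $\ell<1$. By (2) and (S3), each bounded interval satisfies
$$\limsup_{t\to\infty}\big\|e^{4t\partial_x^3}S(1_{tJ}e^{t\Lambda}u)e^{-4t\partial_x^3}-1-iX(E_\infty(J)u)\big\|_{\mathfrak S^2}\lesssim\ell^{1/2}\ell^{3/4}.$$
For the half-lines the limit is zero. Self-adjointness gives $\prod_J\|1+iX(E_\infty(J)u)\|_{\rm op}\le e^{\|u\|^2/2}$. Using (S1) and (S2) and telescoping, we obtain
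$$\limsup_{t\to\infty}\Big\|S_t(u)-\prod_J\big(1+iX(E_\infty(J)u)\big)\Big\|_{\mathfrak S^2}\lesssim\ell^{1/4},$$
with the product ordered as in (S2). So $S_t(u)$ is Cauchy, which proves the claim.

Consequently $\mathcal J_t=e^{-t\Lambda}\mathcal Je^{t\Lambda}$ converges pointwise on the real ball to a map $\mathcal J_+$. Both $\mathcal J_t-\mathrm{Id}$ and $\mathcal J_+-\mathrm{Id}$ are $\frac12$-Lipschitz and vanish at $0$. We can therefore solve $\mathcal J_+(u_+)=\mathcal J(u_0)$ with $\|u_+\|<r$. By (4), $\mathcal J_t(e^{-t\Lambda}\Phi_tu_0)=\mathcal J(u_0)$, so
$$\|e^{-t\Lambda}\Phi_tu_0-u_+\|\le2\|\mathcal J_+(u_+)-\mathcal J_t(u_+)\|\to0 .$$
This proves Theorem A except for its last sentence, which is proved at the end of Section 6.

## 5. Bäcklund maps controlled by the $L^2$ norm

For $\kappa>0$ let $A=i\partial_y+\partial_x^2+2\kappa\partial_x$. Its symbol is
$$a=-\eta-\xi^2+2i\kappa\xi=2i\xi(\kappa-iq).$$
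The function $\psi=e^{\kappa x+i\kappa^2y}\mu$ solves $i\psi_y+\psi_{xx}+u\psi=0$ exactly when $(A+u)\mu=0$.

Call $\kappa$ *admissible* for $u$ if $\|u\|_2\le\delta\kappa^{1/2}$, where $\delta$ is a small absolute constant. We make the constructions for $\kappa=1$. For general $\kappa$, apply them to $\kappa^{-2}u(x/\kappa,y/\kappa^2)$, whose $L^2$ norm is $\kappa^{-1/2}\|u\|_2$. Then evaluate all resulting functions at $(\kappa x,\kappa^2y)$, and multiply $F,N$ by $\kappa^2$ and $w$ by $\kappa$.

### 5.1 The Jost solution

Let $\kappa=1$. Since $|\{|a|\le\lambda\}|=\pi\lambda^2/2$, we have $|a|^{-b}\in L^{2/b,\infty}$. The Hölder and Hausdorff–Young inequalities in Lorentz spaces give
$$\|f\|_{2/(1-b)}\lesssim\||a|^b\hat f\|_2\qquad(0<b<1).$$
Taking $b=\frac12$ and dualizing gives $\|A^{-1}f\|_4\lesssim\|f\|_{4/3}$.

Define $\|f\|_Y=\|\langle a\rangle^{2/3}\hat f\|_2$ and $\|f\|_Z=\|\langle a\rangle^{-1/3}\hat f\|_2$. Then
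$$Y\subset L^2\cap L^6\cap L^\infty_yL^2_x,\qquad L^2+L^{3/2}\subset Z,\qquad \partial_x:Y\to Z. \tag{5}$$
The embedding into $L^\infty_yL^2_x$ uses $\sup_\xi\int\langle a\rangle^{-4/3}d\eta<\infty$. Also $\langle a(\zeta+\zeta')\rangle\sim\langle a(\zeta)\rangle$ for $|\zeta'|\lesssim1$. So a function $g$ with spectrum in the compact set $\{|a|\le1\}$ multiplies $Z$ with norm $O(\|g\|_2)$.

Let $\Pi$ be the Fourier projection onto $\{|a|\le1\}$. For $F\in Z$ set
$$m=A^{-1}(1-\Pi)F\in Y,\qquad \theta_x=\partial_xA^{-1}\Pi F\in L^2\cap L^\infty,$$
$$N=um+\theta_x^2(1+m)+(\Pi F)m+2\theta_xm_x .$$
The function $\theta$ itself is defined in Lemma 5.1. By the bounds above, $N$ is a bounded polynomial map $L^2\times Z\to Z$ whose terms have degree two or three. For $\|u\|_2\le\delta$, the equation
$$F=-u-N$$
therefore has a unique small solution. It is analytic and Lipschitz in $u$, and $\|F+u\|_Z\lesssim\|u\|_2^2$. From now on $F,m,\theta_x,N$ refer to this solution.

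Since $\theta_xm_x=(\theta_xm)_x-\theta_{xx}m$, we can write $N=N_0+\partial_xN_1$, where $N_0,N_1$ are bounded polynomials in $(u,F)$ with values in $L^1$. In particular, **$\hat N$ is continuous**.

Let $N^{(2)}$ be the sum of the quadratic terms of $N$, evaluated at $F=-u$. After rescaling, for $|\xi|\le\kappa$,
$$\kappa^2|\hat N^{(2)}(\xi,\eta)|\lesssim\|u\|_2^2,\qquad \kappa^2|(\hat N-\hat N^{(2)})(\xi,\eta)|\lesssim\kappa^{-1/2}\|u\|_2^3 . \tag{6}$$

**Lemma 5.1.** Let $u\in\mathcal D$ with $\|u\|_2\le\delta$, and define
$$\hat\theta=-1_{|a|\le1}\frac{\hat u+\hat N}{a},\qquad \mu=e^\theta(1+m). \tag{7}$$
Then $\theta\in L^4\cap L^\infty$, $\nabla\mu\in H^\infty$ and $\mu-1-\theta\in L^2$. The function $\mu$ is bounded and is the unique solution of $(A+u)\mu=0$ with $\mu-1\in L^4$.

*Proof.* We have $\hat u/a\in L^2$, because $u\in\partial_xL^2$ and $|\xi/a|\le\frac12$. Also $1/a\in L^{4/3}_{\rm loc}$. Thus $\hat\theta\in L^1\cap L^{4/3}$, and $\theta\in L^4\cap L^\infty$. On $\{|a|\le1\}$ we have $|\xi|+|\eta|\lesssim|a|$, so $\nabla\theta\in H^\infty$.

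The analytic map $u\mapsto F$ commutes with translations. Hence every derivative of $F$ lies in $Z$, and $m\in H^\infty$. The stated bounds on $\mu$ follow. Direct computation gives
$$e^{-\theta}(A+u)\mu=A(\theta+m)+u+N=0 .$$

For uniqueness, let $n\in L^4$ solve $An=-un$. The function $n+A^{-1}(un)\in L^4$ has spectrum in $\{a=0\}=\{0\}$, so it vanishes. Then $\|n\|_4\lesssim\delta\|n\|_4$, and $n=0$. ∎

### 5.2 A functional that detects high frequencies

Define
$$\beta(\kappa;u)=4\kappa^2\operatorname{Re}\hat N(0),\qquad \omega_\kappa=1-\operatorname{Re}\frac{\kappa^2}{(\kappa-ip)(\kappa-iq)} .$$

**Lemma 5.2.** For $u\in\mathcal D$ and admissible $\kappa$,
$$\|u\|_2^2-\beta(\kappa;u)=(2\pi)^{-2}\int\omega_\kappa|\hat u|^2\,d\xi\,d\eta+O(\kappa^{-1/2}\|u\|_2^3). \tag{8}$$

*Proof.* For $F=-u$ we have $u+\Pi F=-Am$, and $-\int mAm=\int m_x^2$. Hence
$$\int N^{(2)}=\int(\theta_x+m_x)^2=\int(\partial_xA^{-1}u)^2 .$$
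The symbol of $\partial_xA^{-1}$ is $1/(2(\kappa-iq))$. Now apply Plancherel's theorem and (6). ∎

We have $0\le\omega_\kappa\le2$, and $\omega_\kappa\ge1-2^{-1/2}$ where $\max(|p|,|q|)\ge\kappa$. As $\kappa\to\infty$, $\omega_\kappa\to0$ uniformly for bounded $p,q$. In particular $\beta(\kappa;u)\to\|u\|_2^2$.

### 5.3 The Bäcklund map

Let $Kf=2\kappa\int_0^\infty e^{-2\kappa s}f(x-s,y)\,ds$. For $u\in\mathcal D$ and admissible $\kappa$, define
$$\tau=K|\mu|^2,\qquad w=\partial_x\log\tau,\qquad B_\kappa u=u+2w_x .$$

**Lemma 5.3.** The function $\tau$ has a positive lower bound, and $B_\kappa u\in\mathcal D$. For fixed $\kappa$, the map $u\mapsto w$ is Lipschitz in the $L^2$ norm. Moreover
$$w=-2\operatorname{Re}K\partial_xA^{-1}(u+N)+\rho_x,\qquad\|\rho\|_1\lesssim\kappa^{-4}\|u\|_2^2 . \tag{9}$$

*Proof.* Take $\kappa=1$. Let $n=|1+m|^2-1$ and $\sigma_s=2\operatorname{Re}(\theta(x-s,y)-\theta(x,y))$. Write $n_s,m_s$ for the values of $n,m$ at $(x-s,y)$. Then
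$$\tau=e^{2\operatorname{Re}\theta}(1+g),\qquad g=2\int_0^\infty e^{-2s}\big(e^{\sigma_s}-1+e^{\sigma_s}n_s\big)\,ds .$$
The bound on $\theta_x$ and (5) give
$$\|\sigma_s\|_{L^2\cap L^\infty}\lesssim s\|u\|_2,\qquad \|n\|_2+\sup_{x,y}\int_0^\infty e^{-s/2}|n_s|\,ds\lesssim\|u\|_2,$$
together with the corresponding Lipschitz bounds in $u$. For small $\delta$ we have $|\sigma_s|\le s$. Hence $\|g\|_{L^2\cap L^\infty}\lesssim\|u\|_2$, the map $u\mapsto g$ is Lipschitz into that space, and $|g|\le\frac12$.

So $\tau$ is bounded below. Since $\nabla\tau\in H^\infty$, we get $w\in H^\infty$ and $B_\kappa u\in\mathcal D$. The identity $\tau_x=2|\mu|^2-2\tau$ gives $w=2(n-g)/(1+g)$, which proves the Lipschitz bound.

Finally let
$$g_1=2\int_0^\infty e^{-2s}(\sigma_s+2\operatorname{Re}m_s)\,ds=2\operatorname{Re}\big(K(\theta+m)-\theta\big).$$
Then
$$g-g_1=2\int_0^\infty e^{-2s}\big[(e^{\sigma_s}-1-\sigma_s)+(e^{\sigma_s}-1)n_s+|m_s|^2\big]\,ds$$
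has $L^1$ norm $O(\|u\|_2^2)$. So does $\rho=\log(1+g)-g_1$. Differentiating $\log\tau=2\operatorname{Re}K(\theta+m)+\rho$ and rescaling gives (9). ∎

**Proposition 5.4.** Let $u\in\mathcal D$, and let $\kappa_1\ne\kappa_2$ be admissible for $u$. Then
$$\|B_{\kappa_1}u\|_2=\|u\|_2,\qquad\beta(\kappa_2;B_{\kappa_1}u)=\beta(\kappa_2;u),\qquad B_{\kappa_2}B_{\kappa_1}u=B_{\kappa_1}B_{\kappa_2}u .$$

*Proof.* Let $e_j=e^{\kappa_jx+i\kappa_j^2y}$ and $\psi_j=e_j\mu_j$, where $\mu_j$ is the Jost solution with parameter $\kappa_j$. Put
$$\Omega_{jk}=\int_{-\infty}^x\bar\psi_j\psi_k\,dx',\qquad c=\frac{\Omega_{12}}{\Omega_{11}},\qquad\psi'=\psi_2-c\psi_1 .$$
Then $u':=B_{\kappa_1}u=u+2\partial_x^2\log\Omega_{11}$.

*Step 1: the Darboux identities.* Let $L_0=i\partial_y+\partial_x^2$. Since $u$ is real, $\partial_y\Omega_{jk}=i(\bar\psi_j\psi_{k,x}-\bar\psi_{j,x}\psi_k)$. Hence $L_0\Omega_{jk}=2\bar\psi_{j,x}\psi_k$. Applying $\partial_x$ and $L_0$ to $c\,\Omega_{11}=\Omega_{12}$ gives
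$$c_x=\frac{\bar\psi_1\psi'}{\Omega_{11}},\qquad L_0c=\frac{2\bar\psi_{1,x}\psi'}{\Omega_{11}}-\frac{2|\psi_1|^2\bar\psi_1\psi'}{\Omega_{11}^2}.$$
Therefore
$$(L_0+u)\psi'=-\psi_1L_0c-2\psi_{1,x}c_x=-2(\partial_x^2\log\Omega_{11})\psi',$$
that is, $(L_0+u')\psi'=0$. We also have
$$\int_{-\infty}^x|\psi'|^2dx'=\Omega_{22}-\frac{|\Omega_{12}|^2}{\Omega_{11}}, \tag{10}$$
since both sides have the same $x$-derivative and vanish as $x\to-\infty$.

*Step 2: identification of $\psi'$.* Write $\Omega_{jk}=\bar e_je_k\tau_{jk}/(\kappa_j+\kappa_k)$. Here $\tau_{jk}$ is an exponentially weighted average of $x$-translates of $\bar\mu_j\mu_k$. By Lemma 5.1, $\tau_{jk}-\bar\mu_j\mu_k\in L^2\cap L^\infty$.

Put $\lambda=2\kappa_1/(\kappa_1+\kappa_2)\ne1$ and write $\psi'=(1-\lambda)e_2\mu'$. Then
$$\mu'-\mu_2=\frac{\lambda}{1-\lambda}\cdot\frac{\mu_2(\tau_{11}-|\mu_1|^2)-\mu_1(\tau_{12}-\bar\mu_1\mu_2)}{\tau_{11}}\in L^2\cap L^\infty .$$
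Assume for now that $\kappa_2$ is admissible for $u'$ too. By uniqueness in Lemma 5.1, $\mu'$ is the Jost solution of $u'$ with parameter $\kappa_2$.

*Step 3: conservation.* Let $\theta',N'$ and $\theta,N$ belong to $u'$ and $u$, with parameter $\kappa_2$. Since $\mu'-\mu_2\in L^2$, Lemma 5.1 gives $\theta'-\theta\in L^2$. Both $\hat u/a$ and $\hat u'/a$ lie in $L^2$. By (7), $(\hat N'-\hat N)/a$ is therefore square integrable near the origin.

The numerator is continuous, and $1/a$ is not square integrable near the origin. Hence $\hat N'(0)=\hat N(0)$, and $\beta(\kappa_2;u')=\beta(\kappa_2;u)$.

This applies to all large $\kappa_2$. Letting $\kappa_2\to\infty$ gives $\|u'\|_2=\|u\|_2$. So the extra admissibility assumption in Step 2 holds automatically.

*Step 4: commutation.* By (10),
$$B_{\kappa_2}u'=u+2\partial_x^2\log\big(\Omega_{11}\Omega_{22}-|\Omega_{12}|^2\big),$$
which is symmetric in the two indices. ∎

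## 6. Proof of Theorem B

Let $P_R$ be the Fourier projection onto $\Gamma_R=\{|p|,|q|\le R\}$. This is a bounded, symmetric subset of the $(\xi,\eta)$-plane. Call a bounded set $Q\subset L^2$ *tight* if
$$\sup_{u\in Q}\|(1-P_R)u\|_2\to0\qquad(R\to\infty).$$
Every precompact set is tight. The truncated vector field
$$V_R(u)=P_R\big(\Lambda u-3\partial_x(u^2)\big)$$
maps $L^2$ to $L^2$ and is Lipschitz on bounded sets.

### 6.1 One Bäcklund map is one time step

Set
$$(T_\kappa u)(x,y)=(B_\kappa u)(x+2/\kappa,y),\qquad h=\frac1{6\kappa^3}.$$

**Lemma 6.1.** Let $Q\subset\mathcal D$ be tight, and fix $R$. As $\kappa\to\infty$,
$$\sup_{u\in Q}\|P_R(T_\kappa u-u)-hV_R(u)\|_2=o(h).$$

*Proof.* First we show that
$$4\kappa^2\hat N\to\widehat{u^2}\quad\text{uniformly on }\Gamma_R\text{ and in }u\in Q. \tag{11}$$
By (6) we may replace $N$ by $N^{(2)}$. Both sides are then uniformly bounded quadratic forms on $L^2$. By tightness it suffices to treat $u=P_Lu$ with $L$ fixed. For such $u$ and large $\kappa$, the spectrum of $u$ lies in $\{|a|\le\kappa^2\}$. The terms containing $m$ then vanish, and $4\kappa^2N^{(2)}=(2\kappa\partial_xA^{-1}u)^2$. The multiplier here is $\kappa/(\kappa-iq)=1+O(L/\kappa)$, which proves (11).

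Now insert (9) into $B_\kappa u=u+2w_x$. On real functions, the operator $u\mapsto2\operatorname{Re}K\partial_xA^{-1}u$ has symbol
$$\frac{2\kappa}{2\kappa+i\xi}\Big(\frac1{2(\kappa-iq)}+\frac1{2(\kappa+ip)}\Big)=\frac{\kappa}{(\kappa+ip)(\kappa-iq)} .$$
So the linear part of $T_\kappa$ has symbol
$$e^{2i(p-q)/\kappa}\,\frac{(\kappa-ip)(\kappa+iq)}{(\kappa+ip)(\kappa-iq)}=1+4ih(p^3-q^3)+O_R(\kappa^{-5})\quad\text{on }\Gamma_R .$$
On $\Gamma_R$, the symbol of $K\partial_xA^{-1}$ is $(2\kappa)^{-1}(1+O_R(\kappa^{-1}))$. By (11), the contribution of $N$ to $\widehat{T_\kappa u}$ is therefore
$$-\frac{i\xi}{2\kappa^3}\widehat{u^2}+o(\kappa^{-3})=-3ih\xi\,\widehat{u^2}+o(h).$$
The contribution of $\rho$ is $O_R(\kappa^{-4})$. Since $\Gamma_R$ has finite measure, the lemma follows. ∎

### 6.2 Orbits are tight

Let $Q\subset\mathcal D$ be tight, with $\|u\|_2\le M$ on $Q$. Put $h_j=2^{-j}$, $\kappa_j=(6h_j)^{-1/3}$ and $T_j=T_{\kappa_j}$. We consider only those $j$ with $\kappa_j\ge M^2/\delta^2$.

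Our constructions commute with translations. By Proposition 5.4, the maps $T_j$ commute and preserve the $L^2$ norm. They also preserve $\beta(\varkappa;\cdot)$ for every $\varkappa\ge M^2/\delta^2$ outside $\{\kappa_j\}$.

Let $Q^*$ be the orbit of $Q$ under the semigroup generated by the $T_j$. Suppose $v\in Q^*$ comes from $u\in Q$. Applying (8) to both functions gives
$$\|(1-P_\varkappa)v\|_2^2\lesssim\int\omega_\varkappa|\hat u|^2+\varkappa^{-1/2}M^3 .$$
The right side tends to $0$ as $\varkappa\to\infty$, uniformly in $u\in Q$. Thus **$Q^*$ is tight**.

### 6.3 The iterates converge

Apply Lemma 6.1 to $Q^*$ and sum over the steps. There are numbers $\epsilon_R(j)$, decreasing to $0$ as $j\to\infty$, such that for all $v\in Q^*$,
$$\Big\|P_R(T_j^nv-v)-h_j\sum_{i=0}^{n-1}V_R(T_j^iv)\Big\|_2\le nh_j\,\epsilon_R(j). \tag{12}$$
In particular $\|P_R(T_j^nv-v)\|_2\le C_Rnh_j$. By tightness, there is a nondecreasing function $\varpi$ with $\varpi(0+)=0$ and
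$$\|T_j^nv-v\|_2\le\varpi(nh_j)\qquad(v\in Q^*). \tag{13}$$

Let $k\ge j$ and $l=2^{k-j}$. Use (12) for $T_k^l$ and for $T_j$, together with (13) and the Lipschitz bound on $V_R$. This gives
$$\sup_{v\in Q^*}\|P_R(T_k^lv-T_jv)\|_2\le h_j\epsilon'_R(j),\qquad\epsilon_R'(j)=2\epsilon_R(j)+C_R\varpi(h_j)\to0 .$$
Because the maps commute, these errors add up without being amplified:
$$T_k^{ln}u-T_j^nu=\sum_{i=0}^{n-1}\big(T_k^lv_i-T_jv_i\big),\qquad v_i=T_k^{li}T_j^{n-1-i}u\in Q^* .$$
So $\|P_R(T_k^{ln}u-T_j^nu)\|_2\le nh_j\epsilon_R'(j)$. Together with tightness and (13), this shows that
$$\Psi_tu=\lim_{j\to\infty}T_j^{\lfloor t/h_j\rfloor}u \tag{14}$$
exists in $L^2$, **uniformly for $u\in Q$ and $0\le t\le T$**.

The limit is continuous in $t$ by (13), and it has constant $L^2$ norm. By (12),
$$P_R\Psi_tu=P_Ru+\int_0^tV_R(\Psi_su)\,ds\qquad\text{for every }R. \tag{15}$$

### 6.4 The limit is the KP-I flow

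Let $u\in Q$, $f(t)=\Psi_tu$ and $v(t)=\Phi_tu$. By (15) and the skew-symmetry of $\Lambda$,
$$\frac d{dt}\langle P_Rf,v\rangle=3\int f^2\,P_Rv_x-6\int(P_Rf)\,vv_x .$$
Integrate in time and let $R\to\infty$. This is justified because $\widehat{v_x}\in C_tL^1$. Since $\int v^2v_x=0$ and $\|f\|_2=\|v\|_2=\|u\|_2$, we obtain
$$\|f(t)-v(t)\|_2^2=-6\int_0^t\!\!\int(f-v)^2v_x .$$
Gronwall's inequality gives $\Psi_tu=\Phi_tu$.

### 6.5 Conclusion

Let $(u_n)\subset\mathcal D$ be Cauchy in $L^2$, and take $Q=\{u_n\}$. For fixed $j$ and $R$, the map $P_RT_j$ is Lipschitz on $Q^*$ by Lemma 5.3. Since $Q^*$ is tight and invariant, $T_j$ is uniformly continuous on $Q^*$. So is each of its iterates.

For fixed $j$, only finitely many iterates occur in (14) when $0\le t\le T$. The uniform convergence in (14) therefore shows that $(\Phi_tu_n)$ is Cauchy in $C([0,T];L^2)$.

A map into a complete metric space that sends Cauchy sequences to Cauchy sequences has a unique continuous extension to the completion of its domain. This gives the extension to $L^2$. The group law, the conservation of the norm and the distributional equation pass to the limit. Theorem B is proved. ∎

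**The last sentence of Theorem A.** Let $u_0\in L^2\cap\mathcal H$ with $\|u_0\|_{\mathcal H}<\varepsilon$. Approximate $u_0$ in both norms by a sequence $Q\subset\mathcal D$. This shows that the two extended flows agree at $u_0$.

By (14), $\{\Phi_tu_0:t\ge0\}$ lies in the closure of $Q^*$, so it is tight. The same holds for $\{e^{-t\Lambda}\Phi_tu_0:t\ge0\}$. Since $P_R:\mathcal H\to L^2$ is bounded, the convergence $e^{-t\Lambda}\Phi_tu_0\to u_+$ in $\mathcal H$ also holds in $L^2$. ∎
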